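\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\NA}{\mathcal{B}}
\newcommand{\ndN}{\mathbb{N}}
\newcommand{\ndZ}{\mathbb{Z}}
\newcommand{\ndR}{\mathbb{R}}
\newcommand{\ndC}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tchi}{\widetilde{\chi}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ot}{\otimes}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rema}[theo]{Remark}

\begin{document}
\title[Imaginary roots of Nichols algebras]
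{The imaginary roots of Nichols algebras of diagonal type at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the large roots of any connected Nichols algebra of diagonal type
at roots of unity in characteristic zero. In each closed cone inside the interior of the imaginary cone,
all but finitely many lattice points are roots, and their multiplicities grow exponentially.
Outside some explicit residue classes, the rate of growth is given by a concave function.
The proof rests on a new structure theorem: the roots in a sublattice of index prime
to the order of the parameters are, with their multiplicities, the roots of another Nichols algebra.
\end{abstract}
\maketitle

\section{Introduction}

By Kharchenko's PBW theorem \cite{Kh}, every Nichols algebra of diagonal type has
roots and root multiplicities, and these determine its Hilbert series.
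Heckenberger showed that they are invariant under a Weyl groupoid \cite{H06}
and classified the finite root systems \cite{H09}. We refer to \cite{HS} for the general theory.

Much less is known about infinite root systems, since the Weyl groupoid produces only the real roots.
Heckenberger and Zheng \cite{HZ} single out the determination of the roots and multiplicities
of a given Nichols algebra as a very difficult problem.
The degrees $k\alpha_1+\alpha_2$ and $k\alpha_1+2\alpha_2$ are treated in \cite{Ro} and \cite{HZ2},
and the degrees up to the first relation in \cite{HZ}.
Angiono and Garc\'ia Iglesias \cite{AG1,AG2}, completing the work begun in \cite{AAH}, proved that
an infinite root system forces infinite Gelfand--Kirillov dimension.
None of these results tells which vectors of large height are roots.

For Kac--Moody algebras the imaginary roots are, roughly, the lattice points of a convex cone
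\cite[Chapter~5]{Kac}. The proof uses the Lie bracket and $\mathfrak{sl}_2$-strings, and it does not carry over to
Nichols algebras. The difficulty is greatest at roots of unity, where the equations of \cite{HZ}
which signal new relations have solutions of positive density.
In this paper we prove an asymptotic form of Kac's theorem in this case.

Let $V$ be of diagonal type and of rank $n\ge2$ over a field of characteristic $0$.
Assume that its Dynkin diagram is connected and that all entries $q_{ij}$ of the braiding matrix
are $N$-th roots of unity. Let $m_\beta$ be the multiplicity of $\beta\in\ndN_0^n$ as a root.
The \emph{imaginary cone} $Z$ consists of the real vectors whose coordinates stay non-negative under
every sequence of reflections. It contains all positive roots which are not real.

\begin{theo}\label{intro1} (see Theorem \ref{main})
Let $C$ be a closed cone such that $C\setminus\{0\}$ lies in the interior of $Z$.
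\begin{enumerate}
\item There is $c>1$ such that all but finitely many $\beta\in C\cap\ndZ^n$ are roots
with $m_\beta\ge c^{|\beta|}$.
\item There is a positive concave function $\psi$ on the interior of $Z$, homogeneous of degree one
and independent of $C$, such that
$$\log m_\beta=\psi(\beta)+o(|\beta|)$$
for the $N$-primitive non-central vectors $\beta\in C\cap\ndZ^n$.
\end{enumerate}
\end{theo}

Here $\beta$ is $N$-primitive if no prime factor of $N$ divides it, and central if
$\prod_j(q_{ij}q_{ji})^{\beta_j}=1$ for all $i$.
The interior of $Z$ is empty exactly when all reflections exist and a certain congruence subgroup
of the Weyl groupoid is unipotent, see Theorem~\ref{seed}. This happens, for example, for finite root systems and in affine Cartan type.

The tool which replaces the Lie bracket is our second result.

\begin{theo}\label{intro2} (see Theorem \ref{sublattice})
Let $L\subseteq\ndZ^n$ be a sublattice such that the torsion subgroup of $\ndZ^n/L$ has order prime to $N$.
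Then there is an $L$-graded vector space, braided by the same bicharacter as $V$, whose Nichols algebra has
the multiplicity $m_\beta$ in every degree $\beta\in L$.
\end{theo}

This is an analog of Borcherds' theorem on fixed point subalgebras of Kac--Moody algebras \cite{Bo}.
For lines and hyperplanes, related subquotients were constructed algebraically in \cite{AAH,AG1}.
The new point is that $L$ may have finite index. We do not construct a subquotient of $\NA(V)$ in this case.
Instead we take the perverse sheaves attached to $\NA(V)$ by Kapranov and Schechtman \cite{KS},
consider them in characteristic $p$ as in \cite{SW}, twist them by an Artin--Schreier sheaf, and pass to nearby cycles.
Theorem~\ref{intro1} also resembles results of Benoist and Quint on limit cones of
Zariski dense groups \cite{Be,Qu}.

We use no classification of Nichols algebras. We do not treat parameters of infinite order or
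roots near the boundary of $Z$, and we give no closed formula for $\psi$.

The paper is arranged as follows. Section~\ref{basic} fixes the notation, and
Section~\ref{sheaves} contains the proof of Theorem~\ref{intro2}.
In Section~\ref{bounds} we deduce lower bounds for multiplicities.
In Section~\ref{growth} we show that exponential growth, once it occurs, spreads over the interior of $Z$,
and in Section~\ref{existence} we show that it does occur.
Theorem~\ref{intro1} is proved in Section~\ref{final}.

\section{Basic definitions and properties}
\label{basic}

Let $\ndN=\{1,2,\dots\}$ and $\ndN_0=\ndN\cup\{0\}$. Since the $q_{ij}$ are roots of unity, we may work over $\ndC$.
Let $\Lambda=\ndZ^n$, with standard basis $\alpha_1,\dots,\alpha_n$. The \textbf{height} $|x|$ of $x\in\ndR^n$
is the sum of its coordinates, and $\|x\|$ is its maximum norm.
Let $\chi$ be the bicharacter with $\chi(\alpha_i,\alpha_j)=q_{ij}$, where $q_{ij}^N=1$, and let
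$\tchi(\beta,\gamma)=\chi(\beta,\gamma)\chi(\gamma,\beta)$.
We call $\beta$ and $\gamma$ \textbf{adjacent} if $\tchi(\beta,\gamma)\ne1$.
Connectedness of a family of vectors refers to this relation.
Unless stated otherwise, congruences and classes are taken modulo $N\Lambda$.

A \textbf{graded space} is a vector space $W=\bigoplus_{0\ne\gamma\in\ndN_0^n}W_\gamma$ with finite-dimensional
components and with the diagonal braiding given by $\chi$. The Hilbert series of $\NA(W)$ has a unique expansion
\begin{align}\label{hilbert}
H_W=\prod_\gamma\Big(\sum_{0\le k<h_\gamma}t^{k\gamma}\Big)^{m^W_\gamma},
\end{align}
where $h_\gamma$ is the order of $\chi(\gamma,\gamma)$ if $\chi(\gamma,\gamma)\ne1$, and $h_\gamma=\infty$ otherwise.
By \cite{Kh}, the \textbf{multiplicities} $m^W_\gamma$ are non-negative. (As usual, a PBW generator of degree $\gamma$
and infinite height with $h_\gamma<\infty$ also contributes to $h_\gamma\gamma$.)
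The vectors with $m_\gamma^W>0$ are the \textbf{positive roots}. We put $m^W_\gamma=0$ outside $\ndN_0^n$.

The elements of a homogeneous basis $I$ of $W$ are called \textbf{letters}. They define the \textbf{fine grading}
of $\NA(W)$ by the free abelian group on $I$, and hence fine roots and fine multiplicities.
By the uniqueness of \eqref{hilbert}, $m^W_\beta$ is the sum of the fine multiplicities in the fine degrees over $\beta$.
A fine multiplicity depends only on the letters in the support of the degree. Therefore
$m_\beta^U\le m_\beta^W$ for each graded subspace $U\subseteq W$.

\begin{lemm}\label{support}
(1) Fine roots have connected support. Two adjacent fine roots are supported in the same connected component of $I$.

(2) The sum of a finite connected set of letters is a fine root.
\end{lemm}

\begin{proof}
(1) holds since $\NA(W)$ is the tensor product of the Nichols algebras of the components.

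(2) Number the letters $v_1,\dots,v_r$ such that each $v_k$ with $k>1$ is adjacent to an earlier one.
Let $y_1=v_1$ and $y_k=(\operatorname{ad}v_k)(y_{k-1})$, and view $\NA(W)$ inside the quantum shuffle algebra.
The coefficient of a word $u'v_ku''$ in $y_k$ is the coefficient of $u'u''$ in $y_{k-1}$ times
a non-zero multiple of $1-\tchi(\deg v_k,\deg u'')$. Every word in $y_{k-1}$ has a suffix $u''$ for which this factor is non-zero.
Thus $y_r\ne0$. It is a coinvariant of the projection which kills $v_1$, and in fine degrees containing $v_1$ once,
the dimension of the space of coinvariants is the multiplicity.
\end{proof}

Let $V$ be the graded space with one letter in each degree $\alpha_i$, and write $m_\beta=m_\beta^V$.
Except in Section~\ref{sheaves}, we assume that $n\ge2$, that $\alpha_1,\dots,\alpha_n$ is connected, and that $N\ge3$.
(If $N=2$, replace it by $4$.)

We recall the reflections from \cite{Ro,H06,HS}. For $i\ne j$ there is $a_{ij}\in\ndN_0\cup\{\infty\}$ such that
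$m_{\alpha_j+k\alpha_i}$ is $1$ for $0\le k\le a_{ij}$ and $0$ otherwise.
If $q_{ii}=1$ and $\alpha_i,\alpha_j$ are adjacent, then $a_{ij}=\infty$.
If $q_{ii}\ne1$, then $a_{ij}<N$ for all $j\ne i$, and the \textbf{reflection} at $\alpha_i$ replaces
$\alpha_i$ by $-\alpha_i$ and $\alpha_j$ by $\alpha_j+a_{ij}\alpha_i$. The new basis is connected.
The Nichols algebra defined by $\chi$ and the new basis has the same positive roots and multiplicities as before,
except that $\alpha_i$ is replaced by $-\alpha_i$.

A \textbf{base} is an ordered basis obtained from the standard one by reflections.
The members of bases and their negatives are the \textbf{real roots}. The \textbf{imaginary cone} is
$$Z=\bigcap_{X\text{ a base}}\ \sum_{\alpha\in X}\ndR_{\ge0}\,\alpha .$$
A positive root which is not real lies in $Z$. In particular, so does every root of multiplicity greater than one.

Let $\Sigma$ consist of the real roots and of the roots $\pm(\alpha'+kN\alpha)$, $k\ge0$, where
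$\alpha,\alpha'$ are adjacent members of a base and $\chi(\alpha,\alpha)=1$.
All elements of $\Sigma$ are primitive and non-central.

\begin{lemm}\label{hull}
Let $K\subseteq\ndR^n_{\ge0}$ be a closed convex cone which contains all limits of $\beta/|\beta|$
along sequences of distinct positive roots $\beta\in\Sigma$. Then $Z\subseteq K$.
\end{lemm}

\begin{proof}
Let $x\notin K$. There is a linear form $f$ with $f(x)<0$ and $f>0$ on $K\setminus\{0\}$.
For a base $X$, let $\nu(X)$ be the number of $\beta\in\Sigma$ which are positive with respect to $X$ and satisfy $f(\beta)<0$.
This number is finite for the standard base, and hence for all bases.
If $\alpha\in X$ and $f(\alpha)<0$, then finiteness forces $\chi(\alpha,\alpha)\ne1$, and the reflection at $\alpha$ lowers $\nu$.
Thus $f\ge0$ on some base, and $x\notin Z$.
\end{proof}

\section{The roots in a sublattice}
\label{sheaves}

Let $p$ be a prime not dividing $N$. We work with varieties over $\overline{\mathbb F}_p$ and with sheaves over
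$\overline{\mathbb Q}_\ell\cong\ndC$, where $\ell\ne p$, see \cite{BBD}. We write $e(\cdot)$ for the Euler characteristic.
For $\zeta^N=1$ and an invertible function $f$, let $\cK_\zeta(f)$ be the Kummer sheaf with monodromy $\zeta$ around a simple zero of $f$.
For any function $f$, let $\cA(f)$ be the Artin--Schreier sheaf of a fixed non-trivial character of $\mathbb F_p$.

For $\beta\in\ndN_0^n$ let $X_\beta$ be the space of tuples $(f_1,\dots,f_n)$ of monic polynomials with $\deg f_i=\beta_i$.
Its points are the divisors $\sum_a\gamma_a[x_a]$ with distinct $x_a\in\Aff^1$ and $\sum_a\gamma_a=\beta$.
The multisets $\{\gamma_a\}$ define a stratification. The closed stratum is called the diagonal, and $0$ denotes the point $\beta[0]$.
Let $\cI_\beta$ be the intersection complex of the local system
$$\operatorname{sgn}\ot\bigotimes_i\cK_{q_{ii}}(\operatorname{disc}f_i)\ot\bigotimes_{i\ne j}\cK_{q_{ij}}(\Res(f_i,f_j))$$
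on the open stratum. Here $\operatorname{sgn}$ comes from the sign character of the covering $\Aff^{|\beta|}\to X_\beta$.

\begin{lemm}\label{KS}
We have $\sum_\beta e((\cI_\beta)_0)\,t^\beta=H_V^{-1}$.
\end{lemm}

\begin{proof}
For the analogous sheaf on the complex variety $X_\beta(\ndC)$, the stalk at $0$ has cohomology
$\operatorname{Tor}_j^{\NA(V)}(\ndC,\ndC)_\beta$ in degree $-j$ by \cite[Section~3.3]{KS}; see also \cite{SW}.
This gives the formula over $\ndC$. (Replacing the $q_{ij}$ by Galois conjugates does not change $H_V$.)

The stalks are the same in characteristic $p$. Indeed, $\cI_\beta$ is the sign part of the direct image of
the intersection complex of a Kummer sheaf on $\Aff^{|\beta|}$. Over the Witt vectors of $\overline{\mathbb F}_p$,
each stratum of the arrangement of diagonals is the complement of a relative normal crossing divisor in its wonderful model.
Hence complexes with lisse tame cohomology sheaves along the strata are stable under direct images between unions of strata,
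and these direct images commute with base change. The intersection complex is obtained by iterating such direct images and truncations.
\end{proof}

Let $\beta=\gamma_1+\dots+\gamma_r$, and let $X^\circ\subseteq\prod_aX_{\gamma_a}$ be the open set of pairwise disjoint divisors.
The addition map $X^\circ\to X_\beta$ is \'etale. On $X^\circ$ we have the rank one local system
$$\cR=\bigotimes_{i,j}\cK_{q_{ij}}\Big(\prod_{a\ne b}\Res(f_{a,i},f_{b,j})\Big).$$
The functions in this formula are invariant under the permutations of factors with equal $\gamma_a$, so $\cR$ is equivariant for them.

\begin{defi}
A family of complexes $\cF_\beta$ on $X_\beta$, with $\cF_0=\ndC$, is \textbf{factorizable} if each $\cF_\beta$ is equivariant
under translations and, for each decomposition of $\beta$, its pullback to $X^\circ$ is isomorphic to
$(\cF_{\gamma_1}\boxtimes\dots\boxtimes\cF_{\gamma_r})\ot\cR$.
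The isomorphism has to commute with the permutations of factors with equal $\gamma_a$,
which act on the external product with the Koszul sign rule.
\end{defi}

The family $(\cI_\beta)$ is factorizable. It suffices to check this on the open stratum, where it follows from the
product formulas for discriminants and resultants. The factor $\operatorname{sgn}$ accounts for the Koszul signs of the shifts $[|\gamma_a|]$.

\begin{lemm}\label{JH}
For each factorizable family $(\cF_\beta)$ of perverse sheaves there is a graded space $W$ with
$\sum_\beta e((\cF_\beta)_0)\,t^\beta=H_W^{-1}$, such that $W_\gamma=0$ whenever $\cF_\gamma=0$.
\end{lemm}

\begin{proof}
By translation equivariance, a composition factor of $\cF_\gamma$ supported in the diagonal is the constant sheaf $\ndC[1]$ on the diagonal.
Let $\dim W_\gamma$ be its multiplicity.

These numbers determine all composition factors of $\cF_\beta$. Indeed, consider the factors whose support has its generic point in the
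stratum of type $\{\gamma_1,\dots,\gamma_r\}$. This stratum is universally homeomorphic to the quotient, by permutations,
of the locus $Y\subseteq X^\circ$ where every divisor is concentrated in one point.
Composition series of the $\cF_\gamma$ induce a filtration of $\boxtimes_a\cF_{\gamma_a}$ by total index, which is stable under the permutations.
Its associated graded object is a sum of external products of simple perverse sheaves.
Such a product is simple, and it is supported in $Y$ only if each factor is supported in a diagonal.
Hence the factors in question are the intersection complexes of the constituents of the local system
which descends from $\bigotimes_aW_{\gamma_a}[1]\ot\cR|_Y$.

Now form the sheaves $\cI^W_{\tilde\beta}$ for the fine degrees $\tilde\beta$ of $W$. If $\tilde\beta$ lies over $\beta$, there is a finite map
$\pi:X_{\tilde\beta}\to X_\beta$, which replaces a point $x$ coloured by a letter of degree $\gamma$ by $\gamma[x]$.
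Since $\chi$ and $\Res$ are bimultiplicative, the perverse sheaves $\bigoplus_{\tilde\beta}\pi_*\cI^W_{\tilde\beta}$ form a factorizable family.
Finite direct images commute with intermediate extensions, so only single letters contribute composition factors supported in the diagonal.
Thus this family has the same composition factors as $(\cF_\beta)$. As $\pi^{-1}(0)=\{0\}$, the claim follows from Lemma~\ref{KS} for $W$.
\end{proof}

Let $\theta:\Lambda\to\mathbb F_p$ be a homomorphism. Let $s:X_\beta\to\Aff^1$ be the function
$$s\Big(\sum_a\gamma_a[x_a]\Big)=\sum_a\theta(\gamma_a)x_a .$$
It is a linear combination of the subleading coefficients of the $f_i$.
Let $\cN_\beta$ be the complex of nearby cycles at $z=0$ of $\cI_\beta\ot\cA(s/z)$, considered as a family over the punctured $z$-line.

\begin{lemm}\label{nearby}
The $\cN_\beta$ form a factorizable family of perverse sheaves. We have $\cN_\beta=0$ if $\theta(\beta)\ne0$, and
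$(\cN_\beta)_0\cong R\Gamma(X_\beta,\cI_\beta\ot\cA(s))$ for all $\beta$.
\end{lemm}

\begin{proof}
Nearby cycles preserve perversity and commute with smooth pullback and with external products \cite[Section~4]{Il}.
Since $s$ is additive, this gives the factorization isomorphisms.

Let $u\in\Gm$ multiply $z$ and all points $x_a$ by $u^N$. The sheaf $\cI_\beta\ot\cA(s/z)$ is equivariant for this action.
Hence each cohomology group of $(\cN_\beta)_0$, as a representation of the inertia group at $z=0$, is isomorphic to its pullbacks under all
dilations of $z$. Such a representation is tame, as observed by Verdier \cite{Ve}: its simple constituents descend along $z\mapsto z^d$ for every $d$
prime to $p$, so their Swan conductors are divisible by all these $d$.
Thus the stalk can be computed on the covers $z=y^d$, where $N\mid d$ and $p\nmid d$.
On such a cover the $\Gm$-action contracts $X_\beta\times\Aff^1$ to the origin. So the stalk at the origin of the direct image from
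$X_\beta\times\Gm$ is the global cohomology of $X_\beta\times\Gm$.
The action also trivializes the family, and this cohomology is $R\Gamma(X_\beta,\cI_\beta\ot\cA(s))\ot R\Gamma(\Gm)$.
The group $H^1(\Gm)$ dies in the limit over $d$. This proves the formula for the stalk.

Translation by $a$ changes $s$ by $\theta(\beta)a$. If $\theta(\beta)=0$, it follows that $\cN_\beta$ is equivariant.
Otherwise $X_\beta\cong\Aff^1\times s^{-1}(0)$, and $(\cN_\beta)_0=0$ because $\cA(x)$ has no cohomology on $\Aff^1$.
A fixed translation only twists the family by a sheaf on the $z$-line, so all stalks on the diagonal vanish.
Every other point has some $\gamma_a$ with $\theta(\gamma_a)\ne0$, and factorization gives $\cN_\beta=0$.
\end{proof}

Define integers $b_\gamma$ by $H_V^{-1}=\prod_\gamma(1-t^\gamma)^{b_\gamma}$.

\begin{lemm}\label{euler}
We have $\sum_\beta e((\cN_\beta)_0)\,t^\beta=\prod_{\theta(\gamma)=0}(1-t^\gamma)^{b_\gamma}$.
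\end{lemm}

\begin{proof}
By Lemma~\ref{nearby} and \cite{La}, $e((\cN_\beta)_0)$ is the Euler characteristic with compact support of $\cI_\beta\ot\cA(s)$.
It can be computed stratum by stratum.

Choose complexes of vector spaces $C_\gamma$ with $e(C_\gamma)=-b_\gamma$, and place them as constant complexes on the diagonals.
Let $\cC_\beta$ be the component of degree $\beta$ of their graded symmetric algebra with respect to addition of divisors.
This family is factorizable with $\cR$ replaced by the trivial sheaf. By Lemma~\ref{KS}, its stalks on the diagonals have the same
Euler characteristics as those of $(\cI_\beta)$.
For a complex $K$ of vector spaces, the virtual representation of the symmetric group on $K^{\ot r}$ depends only on $e(K)$.
Hence on each stratum the classes of $\cI_\beta$ and $\cC_\beta$ in the Grothendieck group of local systems differ by
tensoring with a rank one local system of order dividing $N$.

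Such a twist does not change the Euler characteristic with compact support of a local system with finite monodromy.
Indeed, pass to a Galois cover with group $\Gamma$ which trivializes the local system, and then to the $\mu_N$-torsor which trivializes the twist.
An element $(g,\zeta)\in\Gamma\times\mu_N$ with $\zeta\ne1$ has trace zero on the alternating sum of the cohomology groups with compact support,
since its part of order prime to $p$ has no fixed points \cite[Theorem~3.2]{DL}.

So we may replace $\cI_\beta$ by $\cC_\beta$. The K\"unneth formula gives
$$\bigoplus_\beta R\Gamma_c(X_\beta,\cC_\beta\ot\cA(s))\cong
\Sym\Big(\bigoplus_\gamma C_\gamma\ot R\Gamma_c(\Aff^1,\cA(\theta(\gamma)x))\Big).$$
The last factor is $\ndC[-2]$ if $\theta(\gamma)=0$ and zero otherwise.
\end{proof}

A sublattice $L\subseteq\Lambda$ is called \textbf{admissible} if the torsion subgroup of $\Lambda/L$ has order prime to $N$.

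\begin{theo}\label{sublattice}
Let $U$ be a graded space and let $L$ be admissible. There is a graded space $W=U^L$, concentrated in degrees in $L$,
such that $m^W_\beta=m^U_\beta$ for all $\beta\in L$.
If $\gamma\in L$ is not a sum of two or more positive roots of $U$ lying in $L$, then $\dim W_\gamma=m^U_\gamma$.
\end{theo}

\begin{proof}
Assume first that $U=V$ and $L=\ker\theta$. By Lemmas~\ref{JH}, \ref{nearby} and \ref{euler}, there is $W$ with degrees in $L$ and
$H_W^{-1}=\prod_{\gamma\in L}(1-t^\gamma)^{b_\gamma}$.
A finite $h_\gamma$ divides $N$, so $h_\gamma\gamma\in L$ if and only if $\gamma\in L$. By \eqref{hilbert}, $W$ has the required multiplicities.

The series $H_W$ determines the numbers $\dim W_\gamma$ recursively. So in general it suffices to construct $W$ up to a given height.
Then we may assume that $U$ is finite-dimensional. We may also replace $L$ by $L+d\Lambda$ for a suitable $d$ prime to $N$.
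Now $L$ is reached from $\Lambda$ by steps of prime index not dividing $N$, and at each step we apply the first case to the fine grading.

The last claim holds because the degrees of the letters of $W$ are positive roots of $U$.
\end{proof}

\begin{rema}
The condition on $L$ cannot be dropped. Let $q$ have order $5$, and let $q_{11}=q$, $q_{12}q_{21}=q^{-2}$, $q_{22}=-1$.
The positive roots are $(1,0)$, $(2,1)$, $(1,1)$, $(0,1)$. Those in $2\ndZ\times\ndZ$ are $(2,1)$ and $(0,1)$.
They are adjacent, but their sum is not a root.
\end{rema}

\section{Lower bounds for multiplicities}
\label{bounds}

\begin{defi}
A \textbf{frame} is a connected family $\gamma_1,\dots,\gamma_r\in\Lambda$, $r\ge2$, which is linearly independent modulo every prime factor of $N$.
A family of vectors is \textbf{level} if some linear form which is positive on $\alpha_1,\dots,\alpha_n$ is constant on it.
\end{defi}

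Being a frame depends only on the classes of the $\gamma_j$, and a frame spans an admissible lattice.
In this section $W$ is any graded space, and roots and multiplicities refer to $W$.

\begin{prop}\label{product}
Let $\gamma_1,\dots,\gamma_r$ be a level frame of positive roots. Let $U$ be the $\ndZ^r$-graded space with $m^W_{\gamma_j}$ letters in
the $j$-th standard degree $e_j$, and with the bicharacter pulled back along $e_j\mapsto\gamma_j$. Then for all $x\in\ndN^r$,
$$m^W_{x_1\gamma_1+\dots+x_r\gamma_r}\ \ge\ m^U_x\ \ge\ \prod_j\binom{m^W_{\gamma_j}}{x_j}.$$
In particular, $m^W_{\gamma+\delta}\ge m^W_\gamma m^W_\delta$ for every level frame $\gamma,\delta$ of positive roots.
\end{prop}

\begin{proof}
Let $L=\sum_j\ndZ\gamma_j$, and let $f$ be a positive linear form with $f(\gamma_j)=1$ for all $j$.
On the positive roots in $L$, the values of $f$ are positive integers. So no $\gamma_j$ is a sum of several of them,
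and $U\subseteq W^L$ by Theorem~\ref{sublattice}. The second inequality is Lemma~\ref{support}(2).
\end{proof}

We will use the standard fact that, in rank at least two, an $N$-primitive class modulo a power of $N$ contains primitive vectors in every open cone.

\begin{lemm}\label{split}
Let $r\ge2$. There are constants $B,R$, depending only on $N$ and $r$, such that each $N$-primitive $x\in\ndZ^r$ can be written as
$x=\sum_jb_j\gamma_j$ with integers $1\le b_j\le B$ and a level family $\gamma_j\equiv e_j$ satisfying $\|\gamma_j-x/|b|\,\|\le R$.
\end{lemm}

\begin{proof}
Choose a primitive $b\in\ndN^r$ in each $N$-primitive class, and take the one with $b\equiv x$.
The solutions of $\sum_jb_j\gamma_j=x$ with $\gamma_j\equiv e_j$ form a non-empty translate of a fixed full lattice in the space of real solutions.
So for each $S$ there is a solution at bounded distance from $y_j=(x-Sb)/|b|+Se_j$, with a bound independent of $x$ and $S$.
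For a large constant $S$, a linear form close to the height is constant on this solution.
\end{proof}

\begin{prop}\label{twins}
For $r\ge2$ and $K\ge1$ there is a constant $D=D(N,r,K)$ with the following property.
If $\gamma_1,\dots,\gamma_r$ is a level frame with $u_j=m^W_{\gamma_j}\ge D$ for all $j$, then
$$m^W_{x_1\gamma_1+\dots+x_r\gamma_r}\ge\prod_j(u_j/D)^{x_j}$$
for all $x\in\ndN^r$ with $\max_jx_j\le K\min_jx_j$.
\end{prop}

\begin{proof}
By Proposition~\ref{product} it suffices to estimate $m^U_x$. We use that $\binom{u}{b}\ge(u/b)^b$ for $u\ge b$.
Put $\mu_y=m_y^U/B^2$. If $y=\sum_jb_j\delta_j$ as in Lemma~\ref{split} and all $\mu_{\delta_j}\ge1$, then Proposition~\ref{product}, applied to $U$, gives
\begin{align}\label{recursion}
\mu_y\ge\prod_j\mu_{\delta_j}^{\,b_j}.
\end{align}

Let $x$ be $N$-primitive. Split $x$, and keep splitting each vector obtained as long as its height is at least $T$.
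Since $|b|\ge2$, all these vectors have distance at most $2R$ from the ray through $x$.
They have height at least $T/(rB)-rR$, unless no splitting takes place.
So for a large constant $T=T(N,r,K)$ they all lie in $\ndN^r$, and the process stops.
If $D\ge TB$, then each terminal vector $y$ satisfies
$$\mu_y\ge B^{-2}\prod_j\binom{u_j}{y_j}\ge\prod_j(u_j/D)^{y_j}\ge1 .$$
By \eqref{recursion}, the claim holds for $x$.

Now let $x$ be arbitrary. If $x_1$ is bounded, the binomial estimate suffices.
Otherwise divide the letters of degree $e_1$ into two nearly equal sets, which gives a grading by $\ndZ^{r+1}$.
Write $x_1$ as a sum of two nearly equal integers, one of them congruent to $1$ modulo $N$.
This lifts $x$ to an $N$-primitive vector, to which the first case applies with $r+1$ and $3K$. The claim follows with a larger $D$.
\end{proof}

We say that $W$ is \textbf{rich} if there are a frame $\gamma,\delta$, a non-empty open cone in their plane, and $c>1$,
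such that $m^W_\beta\ge c^{|\beta|}$ for all $\beta\in\ndZ\gamma+\ndZ\delta$ in this cone. Let $u_1$ be an integer with $u_1\ge 2D(N,2,2)$.

\begin{lemm}\label{rich}
(1) If a level frame $\gamma,\delta$ satisfies $m_\gamma^W,m_\delta^W\ge u_1$, then $W$ is rich.

(2) If $W$ is finite-dimensional and rich, then it is rich for its fine grading.

(3) Let $U$ be $\ndZ^2$-graded, with one letter of degree $e_1$ and $(N+1)u_1$ letters of degree $e_2$, where $e_1,e_2$ are adjacent.
Then $U$ is rich with respect to the frame $e_1,e_2$.
\end{lemm}

\begin{proof}
(1) is a case of Proposition~\ref{twins}.

(2) The cone contains level frames of arbitrarily large height which are congruent to $\gamma,\delta$.
The number of fine degrees over a vector grows only polynomially. So some such frame lifts to two fine degrees of multiplicity at least $u_1$.
They form a level frame, and (1) applies.

(3) Let $v$ be the letter of degree $e_1$. Divide the other letters into $u_1$ single letters and $u_1$ sets of size $N$.
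Consider the single letters and, for each set, the sum of $v$ and its elements. These $2u_1$ fine degrees are roots by Lemma~\ref{support}(2).
Each contains a letter which occurs in no other. Hence they span a direct summand $L$ of the fine lattice,
and they are indecomposable among the non-negative vectors of $L$.
By Theorem~\ref{sublattice}, $U^L$ has a letter in each of these degrees. Their images in $\ndZ^2$ are $e_2$ and $e_1+Ne_2$,
which form a connected basis. Apply Proposition~\ref{twins} to the span of these letters, graded by this basis.
\end{proof}

\section{The growth function}
\label{growth}

We return to $V$. In this section a \textbf{coset} is a set $A=a+L$, where $a\in\Lambda$ and $L\subseteq N\Lambda$ is a non-zero sublattice.
For $0\ne y\in\ndR L$ let
$$\psi_A(y)=\liminf\ \tau^{-1}\log m_\beta\qquad(\beta\in A,\ \tau\to\infty,\ \beta/\tau\to y),$$
where $\log0=-\infty$. This function is lower semicontinuous and homogeneous of degree one.
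Let $\psi$ be the minimum of the $\psi_A$ over all $N$-primitive classes $A$, and let
$$\Omega=\{y\mid\psi(y)>0\}.$$
This is an open cone contained in $Z$.

\begin{lemm}\label{sum}
Let $A_j=a_j+L_j$, $1\le j\le r$, be cosets such that $a_1,\dots,a_r$ is a frame.
Let $z_j\in\ndR L_j$ be linearly independent vectors of equal height with $\psi_{A_j}(z_j)>0$.
Let $b\in\ndN^r$ and $A=\{\sum_jb_j\gamma_j\mid\gamma_j\in A_j\}$. Then
$$\psi_A\Big(\sum_jb_jz_j\Big)\ge\sum_jb_j\psi_{A_j}(z_j).$$
\end{lemm}

\begin{proof}
Let $\beta\in A$ with $\beta/\tau\to\sum_jb_jz_j$. The solutions of $\beta=\sum_jb_j\gamma_j$ with $\gamma_j\in A_j$ form a translate of a
fixed full lattice in the space of real solutions. So we can choose them with $\gamma_j/\tau\to z_j$.
For large $\tau$ they form a level frame. Proposition~\ref{product} gives $\log m_\beta\ge\sum_jb_j\log m_{\gamma_j}-O(1)$.
\end{proof}

\begin{lemm}\label{allclasses}
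Let $M$ be a power of $N$, let $a_1,\dots,a_n$ be a frame, and let $A_j=a_j+M\Lambda$.
If $\psi_{A_j}(y_j)>0$ for all $j$, then $\psi(\sum_jy_j)\ge\sum_j\psi_{A_j}(y_j)$.
\end{lemm}

\begin{proof}
Let $x=\sum_jy_j$. We may assume that $|x|=1$ and, by semicontinuity, that the $y_j$ are linearly independent.
Let $A$ be an $N$-primitive class modulo $M\Lambda$. There are primitive vectors $b\in\ndN^n$ with $\sum_jb_ja_j\in A$ and with
$b/|b|$ arbitrarily close to $(|y_1|,\dots,|y_n|)$. For these, $\sum_jb_jA_j=A$.
Add to the vectors $y_j/|y_j|$ a common small vector of height zero, so that the resulting $z_j$ satisfy $\sum_jb_jz_j=|b|x$.
Lemma~\ref{sum} and semicontinuity give the required bound for $\psi_A(x)$.
\end{proof}

\begin{prop}\label{nonempty}
Each of the following conditions implies that $\Omega\ne\emptyset$.
\begin{enumerate}
\item There is a frame $\epsilon,\alpha_i$ such that $m_\beta/|\beta|$ is unbounded on the class of $\epsilon$.
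\item $V$ is rich.
\end{enumerate}
\end{prop}

\begin{proof}
We first deduce (1) from (2). Let $\gamma,\delta$ be the given frame and let $\alpha_i$ be adjacent to $\gamma$.
Let $E$ be the subgroup of $\Lambda/N\Lambda$ generated by $\gamma$ and $\delta$.
For each prime $p\mid N$, the elements of the $p$-part of $E$ which are linearly dependent with $\alpha_i$ modulo $p$ lie in a proper subgroup.
For at least one $p$, the kernel of $\tchi(\cdot,\alpha_i)$ on the $p$-part is a proper subgroup as well.
No group is the union of two proper subgroups, so there is $\epsilon\in E$ such that $\epsilon,\alpha_i$ is a frame. This gives (1).

Assume (1). Choose the representative $\epsilon$ such that $m_\epsilon/|\epsilon|\ge(N+1)u_1$, and let $L=\ndZ\epsilon+\ndZ\alpha_i$.
The space $V^L$ has exactly one letter $v$ with degree in $\ndZ\alpha_i$, and this degree is $\alpha_i$.
Its fine roots over $\epsilon$ have multiplicity one and are of the form $w+kv$, where $w$ is a letter and $0\le k<|\epsilon|$.
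The letter $w$ is adjacent to $v$, by assumption if $k=0$ and by Lemma~\ref{support}(1) otherwise.
So for some $k$ there are at least $(N+1)u_1$ letters of degree $\epsilon-k\alpha_i$ adjacent to $v$.
By Lemma~\ref{rich}(3), $\psi_{\alpha_i+NL}$ is positive somewhere.

In particular, (1) holds for the frames $\alpha_i,\alpha_j$ with $\alpha_j$ adjacent to $\alpha_i$.
By connectedness, for every $j$ there is a coset $A_j=a_j+L_j$ such that $a_j\equiv\alpha_j$, $N\alpha_j\in L_j$,
the rank of $L_j$ is at least two, and $\psi_{A_j}$ is positive somewhere. Choose these cosets with maximal $L_j$.
If $\alpha_i,\alpha_j$ are adjacent, then $A_j+NA_i$ is another such coset by Lemma~\ref{sum}, and hence $NL_i\subseteq L_j$.
Thus $N^n\Lambda\subseteq L_j$ for all $j$, and Lemma~\ref{allclasses} shows that $\Omega\ne\emptyset$.
\end{proof}

\begin{prop}\label{spread}
Assume that $\Omega\ne\emptyset$. Then $\Omega$ is the interior of $Z$, and $\psi$ is concave on $\Omega$. Moreover,
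$\log m_\beta=\psi(\beta)+o(|\beta|)$ for the $N$-primitive non-central vectors in any closed cone contained in $\Omega\cup\{0\}$.
\end{prop}

\begin{proof}
Let $y,y'\in\Omega$. Lemma~\ref{allclasses} with $a_j=\alpha_j$, $y_1=y$ and $y_j=y'/(n-1)$ for $j>1$ gives $\psi(y+y')\ge\psi(y)+\psi(y')$.
So $\Omega$ is convex and $\psi$ is concave. It is finite since $m_\beta\le(2n)^{|\beta|}$, and hence continuous on $\Omega$.

Let $\gamma_k$ be $N$-primitive non-central positive roots with
$$|\gamma_k|\to\infty,\qquad \gamma_k/|\gamma_k|\to\xi,\qquad |\gamma_k|^{-1}\log m_{\gamma_k}\to\rho .$$
We claim that $\xi\in\overline\Omega$ and that $\limsup_{x\to\xi}\psi(x)\ge\rho$.

We may assume that all $\gamma_k$ are congruent to one vector $a_1$. Extend $a_1$ to a basis $a_1,\dots,a_n$ modulo $N$.
As $a_1$ is non-central, it is adjacent to some $a_j$. After renumbering, or after adding $a_1$ to $a_2$, it is adjacent to $a_2$.
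Adding $a_2$ to further $a_j$ where necessary, we obtain a frame.
Let $y\in\Omega$ with $|y|=1$ and $y\ne\xi$. Choose $\delta_k\equiv a_2$ with $\delta_k/|\gamma_k|\to y$.
For large $k$, the pair $\gamma_k,\delta_k$ is a level frame, and $m_{\delta_k}$ is exponentially large in $|\gamma_k|$.

Suppose that $\rho>0$, and let $\eta>0$ be small. Fix a large $K$, and then a large $k$.
Let $A=\gamma_k+N(\ndZ\gamma_k+\ndZ\delta_k)$, and let $z$ be the multiple of $K\gamma_k+\delta_k$ of height one.
Then $\|z-\xi\|<\eta$, and Proposition~\ref{twins} with the ratio $2K$ gives $\psi_A(z)>\rho-\eta$.
Apply Lemma~\ref{sum} to $A$ and $a_2+N\Lambda$, the points $z$ and $y$, and $b=(b_1,N)$ with a large $b_1\equiv1$.
We obtain a coset $A_1$ of $N^2\Lambda$ in the class of $a_1$, and a point $y_1$ with $\|y_1-\xi\|<2\eta$ and $\psi_{A_1}(y_1)>\rho-2\eta$.
Now Lemma~\ref{allclasses}, with small vectors $y_2,\dots,y_n\in\Omega$, proves the claim.

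Suppose that $\rho=0$. By Proposition~\ref{product}, the vectors $\gamma_k+N\delta_k\equiv a_1$ have exponentially large multiplicities.
By the first case, $(\xi+Ny)/(N+1)\in\overline\Omega$. By continuity this holds for all $y\in\overline\Omega$ of height one.
Iterating gives $\xi\in\overline\Omega$, and the claim is proved.

By the claim and Lemma~\ref{hull}, $Z\subseteq\overline\Omega$. So the open convex set $\Omega\subseteq Z$ is the interior of $Z$.
Finally, for $\xi\in\Omega$ the claim gives $\rho\le\psi(\xi)$, and the definition of $\psi$ gives the opposite inequality.
The asymptotic formula follows by compactness.
\end{proof}

The results of this section apply equally to the fine grading of any finite connected set of at least two letters of a graded space.

\section{The existence of large multiplicities}
\label{existence}

\begin{lemm}\label{infinite}
Let $L$ be an admissible lattice containing $\alpha_i$. If the letter of degree $\alpha_i$ lies in an infinite connected component of $V^L$,
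then $\Omega\ne\emptyset$.
\end{lemm}

\begin{proof}
Infinitely many letters of the component have congruent degrees. One of them is adjacent to another letter $v$, and hence all of them are.
Take $v$ and $(N+1)u_1$ of these letters different from $v$. Their span can be graded by $\ndZ^2$ as in Lemma~\ref{rich}(3), since $\chi$ depends only on classes.
By Lemma~\ref{rich}(2) it is rich for the fine grading.
Enlarge this set of letters to a finite connected set containing the letter of degree $\alpha_i$.
By Proposition~\ref{nonempty}(2), the fine multiplicities grow exponentially along a sequence in the fine class of this letter.
Therefore $m_\beta/|\beta|$ is unbounded on the class of $\alpha_i$, and Proposition~\ref{nonempty}(1) applies.
\end{proof}

Let $G$ be the set of automorphisms of $\Lambda$ which are congruent to the identity modulo $N$ and map the standard base to a base.
They preserve $\chi$. Hence they commute with reflections, form a group, and permute the bases and the roots.
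Any two congruent bases differ by an element of $G$. So $G$ has finitely many orbits on the real roots.

The eigenvalues of $w\in G$ are congruent to $1$ modulo $N$. Since $N\ge3$, they generate a torsion-free group.
Consequently $w$ is a polynomial in $w^d$ for every $d\ge1$. By Kronecker's theorem, $w$ is either unipotent or has spectral radius greater than one.

\begin{lemm}\label{sparse}
Let $w\in G$ have spectral radius $\lambda>1$, let $F\subset\Lambda$ be finite, and let $\eta>0$.
There are adjacent simple roots $\alpha,\alpha'$, a constant $c>0$, and an admissible lattice $L$, such that the following hold.
\begin{enumerate}
\item $\|w^k\alpha\|\ge c\lambda^k$ for all $k\ge0$.
\item $L$ is stable under a power of $w$, and it contains $\alpha$ and a root congruent to $\alpha'$.
\item For large $k$, the set $L\cap\bigcup_{0\le s\le k}w^sF$ has at most $\eta k$ elements.
\end{enumerate}
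\end{lemm}

\begin{proof}
Some simple root $\alpha$ has a non-zero component in a generalized eigenspace of modulus $\lambda$. It satisfies (1).
Let $\alpha'$ be an adjacent simple root and let $P=\ndZ\alpha+\ndZ\alpha'$.
Vectors fixed by $w$ contribute boundedly to (3). For every other $\rho\in F$ we make the upper density of
$S_\rho=\{s\ge0\mid w^s\rho\in L\}$ as small as we wish.

Assume that $wP=P$. Then $w$ has irrational eigenlines on $P$. Let $L=\ndZ\alpha+\ndZ w^t\alpha'$.
Its index $d_t$ in $P$ is prime to $N$ and tends to infinity with $t$.
If $s,s+d\in S_\rho$ with $d>0$, then $\rho\in P$, and $d_t$ divides the non-zero integer $\det(\rho,w^d\rho)$.
So the gaps of $S_\rho$ tend to infinity with $t$.

Assume that $wP\ne P$, and let $L=P+p\Lambda$ for a large prime $p$.
If $S_\rho$ has upper density at least $\eta'>0$, then by Roth's theorem \cite{Rt} it contains a progression $s,s+d,s+2d$
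with $d\ge1$ bounded in terms of $\eta'$. The space $Q$ spanned by the $w$-orbit of $\rho$ has dimension at least two,
and it is also spanned by the $w^d$-orbit. So $\rho,w^d\rho,w^{2d}\rho$ are linearly independent, or they span the $w$-stable plane $Q$, which differs from the plane of $P$.
For large $p$ the same holds modulo $p$. In both cases their images under $w^s$ cannot all lie in $L$, a contradiction.
\end{proof}

\begin{theo}\label{seed}
The following are equivalent.
\begin{enumerate}
\item $Z$ has non-empty interior.
\item Some real root $\alpha$ satisfies $\chi(\alpha,\alpha)=1$, or $G$ is not unipotent.
\item $\Omega\ne\emptyset$.
\end{enumerate}
\end{theo}

\begin{proof}
Clearly (3) implies (1). If (2) fails, then $\Sigma$ is the set of real roots, and by Kolchin's theorem $G$ fixes a non-zero linear form $f$.
This form is bounded on $\Sigma$. By Lemma~\ref{hull}, $Z\subseteq\ker f$, and (1) fails. It remains to deduce (3) from (2).
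The set $\Omega$ does not depend on the choice of the base.

Assume that $\chi(\alpha,\alpha)=1$ for a real root $\alpha$. We may suppose that $\alpha$ is simple. Let $\alpha'$ be an adjacent simple root,
let $p\nmid N$ be a prime, and let $L=\ndZ\alpha'+p\ndZ\alpha$. No root in $L$ is a multiple of $\alpha$.
So $V^L$ has a letter $v_k$ of degree $\alpha'+kp\alpha$ for each $k\ge0$. We have
$$\tchi(\alpha',\alpha'+kp\alpha)=\tchi(\alpha',\alpha')\,\tchi(\alpha',\alpha)^{kp},$$
and this differs from $1$ for infinitely many $k$. Thus $v_0$ has infinitely many neighbours, and Lemma~\ref{infinite} applies.

Now assume that all reflections exist and that $w\in G$ has spectral radius $\lambda>1$.
Let $F$ be the finite set of roots, positive or negative, whose sign is changed by $w$.
Choose $\eta>0$ with $N^\eta<\lambda$, and take $\alpha,\alpha',L$ from Lemma~\ref{sparse}.
Let $I$ be the component of $V^L$ which contains the letter of degree $\alpha$. By Lemma~\ref{infinite} it suffices to show that $I$ is infinite.
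Suppose that it is finite.

Let $k$ be large with $w^k\alpha\in L$. The roots $\alpha$ and $w^k\alpha$ are both adjacent to a root in $L$ congruent to $\alpha'$.
By Lemma~\ref{support}(1), $w^k\alpha$ is therefore the image of a positive or negative fine root of $I$.

Let $X_0$ be the standard base. Starting from $X_0$, reflect repeatedly at a member of the current base which is negative with respect to $w^kX_0$.
This leads to $w^kX_0$, up to order, and each root changes its sign at most once. The roots at which we reflect lie in $\bigcup_{0\le s\le k}w^sF$.

To each base $X$ on this path we attach a base $Y$ of the fine root system of $I$, such that a fine root is positive for $Y$
exactly if its image is positive for $X$. We start with $Y=I$. Suppose that the next reflection is at $\rho\in X$.
If $\rho$ is not the image of a fine root of $I$, we keep $Y$. Otherwise $\rho\in L$, and the fine root over $\rho$ is unique since $\rho$ has multiplicity one.
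It belongs to $Y$, because $\rho$ is not a sum of several roots positive for $X$. We reflect $Y$ at it.
This multiplies the largest norm of the images of the members of $Y$ by at most $N$.

By Lemma~\ref{sparse}(3), $Y$ changes at most $\eta k$ times. At the end $w^k\alpha$ is a member of $X$, and hence the image of a member of $Y$.
Thus $c\lambda^k\le c'N^{\eta k}$ for a constant $c'$ and infinitely many $k$. This is a contradiction.
\end{proof}

\section{The roots in the imaginary cone}
\label{final}

It remains to deal with the vectors which are not $N$-primitive.

\begin{lemm}\label{ray}
Let $\beta\in\Omega\cap\Lambda$. There is $c>1$ such that $m_{k\beta}\ge c^k$ for all large $k$.
\end{lemm}

\begin{proof}
Let $p>|\beta|^2$ be a prime not dividing $N$, and let $L=\ndZ\beta+p\Lambda$.
Consider the positive roots in $L$ which are congruent to a simple root. By the definition of $\Omega$ they generate $L$.
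By Lemma~\ref{support}(1), all fine roots of $V^L$ over them are supported in one component.

Choose linearly independent $z_1,\dots,z_n\in\Omega$ of equal height with sum $\beta$.
For large $\tau$ choose $\gamma_j\in L$ with $\gamma_j\equiv\alpha_j$, at bounded distance from $\tau z_j$.
This is a level frame with large multiplicities. The vector $\beta$ is an interior point of the cone
$$C'=\Big\{\sum_jx_j\gamma_j\ \Big|\ 0<\max_jx_j\le2\min_jx_j\Big\}.$$
Let $I$ be a finite connected set of letters of $V^L$ whose degrees generate $L$ and which supports all fine roots over the $\gamma_j$.

The span of $I$ has the multiplicity $m_{\gamma_j}$ in degree $\gamma_j$. By Lemma~\ref{rich} it is rich for the fine grading.
Let $Z_I$ be its imaginary cone in $\ndR^I$. By Propositions~\ref{nonempty} and \ref{spread}, $Z_I$ has non-empty interior,
and the fine multiplicities of $N$-primitive vectors grow exponentially there.
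By Proposition~\ref{twins}, over each large point of $C'\cap\sum_j\ndZ\gamma_j$ there is a fine root of multiplicity greater than one.
Hence the image of $Z_I$ contains the interior of $C'$, and some interior point $\tilde x$ of $Z_I$ lies over $\beta$.

We have $|I|>n$. Otherwise the degrees of the letters form a basis of $L$, in which $\beta$ has positive integral coordinates.
Then they all have height at most $|\beta|$. By the choice of $p$ they are proportional to $\beta$, which is absurd.

So the kernel of $\ndZ^I\to L$ is a non-zero direct summand. By prescribing one coordinate in the kernel modulo $N$,
we find an $N$-primitive lift of $k\beta$ at bounded distance from $k\tilde x$. Its fine multiplicity is exponentially large in $k$,
and it is at most $m_{k\beta}$.
\end{proof}

\begin{theo}\label{main}
Let $C$ be a closed cone such that $C\setminus\{0\}$ lies in the interior of $Z$.
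\begin{enumerate}
\item There is $c>1$ with $m_\beta\ge c^{|\beta|}$ for all but finitely many $\beta\in C\cap\Lambda$.
\item The function $\psi$ is positive and concave on the interior of $Z$, and $\log m_\beta=\psi(\beta)+o(|\beta|)$
for the $N$-primitive non-central $\beta\in C\cap\Lambda$.
\end{enumerate}
\end{theo}

\begin{proof}
We may assume that $Z$ has non-empty interior. By Theorem~\ref{seed} and Proposition~\ref{spread}, this interior is $\Omega$, and (2) holds.
By compactness, there is $c_0>1$ with $m_\gamma\ge c_0^{|\gamma|}$ for all large $N$-primitive $\gamma$ in a conical neighbourhood of $C\setminus\{0\}$.

Write $\beta=k\beta_0$ with primitive $\beta_0\in C$. Let $\beta_0=\sum_jb_j\gamma_j$ as in Lemma~\ref{split}.
If $|\beta_0|$ exceeds a suitable constant, then $m_{\gamma_j}/D\ge c_0^{|\gamma_j|/2}$ for all $j$, where $D=D(N,n,B)$.
Proposition~\ref{twins} with $x=kb$ gives $m_\beta\ge c_0^{|\beta|/2}$ for all $k\ge1$.
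The finitely many remaining $\beta_0$ are covered by Lemma~\ref{ray}.
\end{proof}

\begin{exam}
Let $n=2$ and $q_{11}=q_{22}=q_{12}q_{21}=q$, where $q$ is a primitive fifth root of unity.
This Nichols algebra appears at the end of \cite{HZ}, where two defining relations of degree $(3,4)$ are found.
All bases have the same Dynkin diagram, with $a_{12}=a_{21}=4$. Hence
$$Z=\{(x,y)\in\ndR^2_{\ge0}\mid x^2+y^2\le4xy\}.$$
The roots outside $\pm Z$ are real. By Theorem~\ref{main}, for each $\eta>0$ all but finitely many $(x,y)\in\ndN^2$ with
$$2-\sqrt3+\eta\le y/x\le2+\sqrt3-\eta$$
are roots, and their multiplicities grow exponentially.
We may take $N=5$, since the multiplicities depend only on the Dynkin diagram.
The form $\tchi$ is non-degenerate modulo $5$. So $\log m_{(x,y)}=\psi(x,y)+o(x+y)$ in this range, unless $5$ divides both $x$ and $y$.
\end{exam}

\end{document}
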